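\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Pp}{\mathbf{P}^1(\mathbf{F}_q)}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\rn}{\mathrm{n}}
\newcommand{\ra}{\mathrm{a}}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,#1)}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{On moments of twisted $L$-functions without complex conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

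\begin{abstract}
For every large prime $q$ we evaluate, with a power saving error term, the average of $L(f\otimes\chi,1/2+it)L(g\otimes\chi,1/2-it)$ over the characters $\chi$ modulo $q$ and over $t\asymp q^{\eta}$. Here $\eta>0$ is arbitrarily small, and $f$, $g$ are cusp forms or Eisenstein series. Neither factor is conjugated, so the root number is the fourth power of a Gauss sum. We also show that $d(m)d(n)$, with $(m,n)$ in a thin strip, is equidistributed among the residue classes of $mn$ modulo $q$ beyond the range supplied by the Lindel\"of hypothesis. The proof combines the recurrence of a long horocycle with a bound, independent of $q$, for the traces of words in the finite Fourier transform and M\"obius transformations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Moments of degree four}
Let $f$ and $g$ be Hecke eigenforms of level $1$, with eigenvalues $\lambda_f(n)$ and $\lambda_g(n)$. Each may be a holomorphic cusp form, a Maa{\ss} cusp form, or the Eisenstein series $E$, for which $\lambda_E(n)=d(n)$ and $L(E\otimes\chi,s)=L(\chi,s)^2$. Let $q$ be a prime, and let a star restrict a sum to primitive characters. The average
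\begin{equation}\label{conj}
\frac1{\varphi(q)}\sideset{}{^*}\sum_{\chi\mods q}L(f\otimes\chi,1/2)\overline{L(g\otimes\chi,1/2)}
\end{equation}
is now well understood. Young \cite{Yo} obtained a power saving for $f=g=E$. Blomer, Fouvry, Kowalski, Michel and Mili\'cevi\'c \cite{BFKMM} treated the mixed case, and reduced the cuspidal case to a bound for bilinear forms which Kowalski, Michel and Sawin then proved \cite{KMS}. For general moduli and better exponents, see \cite{MQW,Pa,BP}.

These works depend on the complex conjugation in \eqref{conj}, which cancels the normalized Gauss sums $\eps_\chi$ in the two functional equations. Without it one obtains
\begin{equation}\label{nonconj}
\frac1{\varphi(q)}\sideset{}{^*}\sum_{\chi\mods q}L(f\otimes\chi,1/2)L(g\otimes\chi,1/2),
\end{equation}
the first moment of the twists of the form $f\boxplus g$ on $\mathrm{GL}(4)$, with root numbers $\pm\eps_\chi^4$. When $f=g=E$, this leads to the sum of $d_4(n)$ over $n\asymp q^2$ with $n\equiv1\mods q$, and a power saving calls for an error term $O(q^{1-\delta})$. Even the Lindel\"of hypothesis gives only $O(q^{1+\eps})$. This is the obstacle which keeps the known exponent of distribution of $d_4$, for individual prime moduli, at $1/2$; see \cite{Par} for results on average over the residue class. Moments of degree three without conjugation are studied in \cite{FKMS}. In degree four, Radziwi{\l}{\l} and Yang \cite{RY} treat cuspidal representations by averaging over suitably chosen composite moduli, and they save a power of the logarithm.

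We obtain a power saving for each individual prime, after moving the two factors a short distance in opposite directions along the critical line. Fix a smooth function $W$ with compact support in $(0,\infty)$ and put
\[
M_{f,g}(q,T;a)=\frac1{\varphi(q)}\sideset{}{^*}\sum_{\chi\mods q}\overline{\chi}(a)\int_{\Rr}L(f\otimes\chi,\tfrac12+it)\,L(g\otimes\chi,\tfrac12-it)\,W\Bigl(\frac tT\Bigr)\frac{dt}T .
\]
Throughout the paper we assume that
\begin{equation}\label{standing}
0<\eta\le \tfrac1{100},\qquad q^{\eta}\le T\le q^{1/100},\qquad 1\le a<q,\qquad \delta=10^{-6}\eta^2 .
\end{equation}

\begin{theorem}\label{thm-moment}
For every prime $q$ we have
\[
M_{f,g}(q,T;a)=\frac{\lambda_f(\sqrt a)\lambda_g(\sqrt a)}{\sqrt a}\int_\Rr W(t)\,dt+O_{f,g,W,\eta}(q^{-\delta}),
\]
where the main term is zero unless $a$ is a perfect square. In particular,
\[
\frac1{\varphi(q)}\sideset{}{^*}\sum_{\chi\mods q}\int_\Rr L(\chi,\tfrac12+it)^2L(\chi,\tfrac12-it)^2\,W\Bigl(\frac tT\Bigr)\frac{dt}T=\int_\Rr W(t)\,dt+O_{W,\eta}(q^{-\delta}).
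\]
\end{theorem}

The integration does not take the problem out of the critical range. The family has size $qT$ and its conductor is $\asymp(qT)^4$. Moreover the archimedean root numbers at $t$ and $-t$ essentially cancel, so no oscillation is gained from the gamma factors. In the decisive range, orthogonality in $\chi$ and $t$ gives the bound $O(q^\eps)$, just as it does for \eqref{nonconj}.

The arithmetic statement behind Theorem \ref{thm-moment} is the following.

\begin{theorem}\label{thm-strip}
Fix smooth functions $W_1,W_2$ supported in $[1/4,4]$ and a smooth compactly supported function $W_3$ on $\Rr$. For $qT^{3/4}\le N\le qT^{4/3}$ and $h\in\Rr$ put
\[
w(m,n)=\lambda_f(m)\lambda_g(n)W_1\Bigl(\frac mN\Bigr)W_2\Bigl(\frac nN\Bigr)W_3\Bigl(\frac{m-n-h}{N/T}\Bigr).
\]
Then, uniformly in $a$ and $h$,
\[
\sum_{mn\equiv a\mods q}w(m,n)=\frac1q\sum_{m,n}w(m,n)+O(Nq^{-\delta}).
\]
\end{theorem}

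Take $f=g=E$, $h=0$, and non-negative weights with $W_1W_2\ne0$ and $W_3\neq0$. The main term is then $\gg N^2/(qT)$. The Lindel\"of hypothesis gives the error term $O(N^{1+\eps})$, hence an asymptotic formula for strips of width $N/T\ge q^{1+\eps}$. Theorem \ref{thm-strip} gives one unconditionally, with a power saving, for $N/T\ge q^{1-\delta/2}$.

\subsection{Outline of the proof and traces of words}
On $\ell^2(\Pp)$, with standard basis $(\mathbf e_x)$, define unitary operators by
\[
\rho(\mu)\mathbf e_x=\mathbf e_{\mu(x)}\quad(\mu\in\mathrm{PGL}_2(\Fq)),\qquad
\cF\mathbf e_x=\frac1{\sqrt q}\sum_{y\in\Fq}e_q(xy)\mathbf e_y\quad(x\in\Fq),\qquad \cF\mathbf e_\infty=\mathbf e_\infty .
\]

\subsubsection*{From the hyperbola to a horocycle}
Evaluating an automorphic form at the $q+1$ Hecke translates of $p\in\SL_2(\Rr)$ produces a vector $r(p)\in\ell^2(\Pp)$, and $r(\gamma p)=\rho(\gamma)r(p)$ for $\gamma\in\SL_2(\Zz)$. The sum in Theorem \ref{thm-strip}, divided by $N$, is an average of $\langle Kr_f(p),r_g(p)\rangle$ over a horocycle segment of length $T$. Here $K=\cF^{-1}\rho(x\mapsto a/x)\cF$ is essentially the matrix of Kloosterman sums. The bound to be beaten expresses only that $K$ is unitary.

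\subsubsection*{Recurrence}
We cut the segment into short pieces. Many pieces are nearly equivalent under $\SL_2(\Zz)$, and we collect these in packets of size $H$. Summing over a packet leaves one piece, on which $K$ is replaced by an average of conjugates
\[
A=\frac1H\sum_{j=1}^H\rho(\gamma_j)^{-1}K\rho(\gamma_j).
\]

\subsubsection*{The trace method}
As $H$ is a tiny power of $q$, we have to study a high power of $A^*A$. The following bound makes this possible.

\begin{theorem}\label{thm-trace}
Let $n\ge3$ and $\mu_1,\dots,\mu_n\in\mathrm{PGL}_2(\Fq)$. Suppose that no $\mu_i$ fixes $0$ or $\infty$, and that at least one $\mu_i$ does not interchange $0$ and $\infty$. Then
\[
\bigl|\tr\bigl(\cF\rho(\mu_n)\cdots\cF\rho(\mu_1)\bigr)\bigr|\le5^n .
\]
\end{theorem}

Theorem \ref{thm-trace} does not bound the norm of $A$, but it shows that at most $H$ singular values are large. Along the remaining piece of horocycle, the vectors $r_f(p)$ point in many more than $H$ almost orthogonal directions. This follows from classical bounds for shifted convolution sums. Hence only a small part of their mass lies in the exceptional subspace.

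\subsubsection*{The other ranges}
For Theorem \ref{thm-moment} we use an unbalanced approximate functional equation. In its first sum, the terms with $N<qT^{3/4}$ are estimated by counting solutions of a quadratic congruence. The dual sum is a bilinear form in hyper-Kloosterman sums, and a simpler version of the argument above applies to it.

\begin{remark}
(1) We do not evaluate \eqref{nonconj} itself, and we do not improve the exponent of distribution of $d_4$. For bounded $T$ there is no recurrence to exploit, and a single vector may lie in the exceptional subspace. The value of $\delta$ has not been optimized.

(2) Several ideas come from earlier work. Playing a trace bound against a multiplicity goes back to Sarnak and Xue \cite{SX} and is central to \cite{BG}. Bilinear forms in Kloosterman sums were related to products of matrices in $\SL_2$ by Shkredov \cite{Sh}, and to traces of words by Pascadi \cite{Pa} and Blomer--Pascadi \cite{BP}. Their words lie in one finite group $\SL_2(\Zz/q\Zz)$, all of whose non-trivial representations are large when $q$ is prime. Ours do not, and the horocycle supplies the multiplicity instead. Hecke points and horocycles are used to study twisted $L$-functions in \cite{Ve,BM}, and correlations of a Fourier transform with its M\"obius translates appear in \cite{FKM}.
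\end{remark}

Section \ref{sec-prelim} lists the results that we quote. Section \ref{sec-words} contains the trace estimates. Sections \ref{sec-hyp} and \ref{sec-dual} bound the two kinds of bilinear sums, and Section \ref{sec-eval} deduces Theorems \ref{thm-moment} and \ref{thm-strip}.

\subsection{Notation and conventions}
We write $e(x)=e^{2\pi ix}$, $e_q(x)=e(x/q)$ and
\[
\Kl_4(x)=q^{-3/2}\sum_{u_1u_2u_3u_4=x}e_q(u_1+u_2+u_3+u_4)\qquad(x\in\Fq^\times).
\]
This sum is real, and $|\Kl_4(x)|\le4$ by Deligne's theorem. Implied constants may depend on $f$, $g$, $\eta$, $\eps$ and the fixed test functions, and $q$ is assumed to be large. The number $\eps>0$ is small in terms of $\eta$, and may be multiplied by an absolute constant from one line to the next. A \emph{weight} is a smooth function $V$ supported in $[1/4,4]$ with $V^{(j)}\ll_jq^{j\eps}$ for all $j\ge0$. A quantity is \emph{negligible} if it is $O_B(q^{-B})$ for every $B$. Matrices carry the operator norm.

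\section{Arithmetic and analytic preliminaries}\label{sec-prelim}

\subsection{Hecke eigenvalues}
Let $\lambda$ be $\lambda_f$ or $\lambda_g$; it is real-valued. For $x\geq1$ and $0\le y\le x$ we have
\begin{align}
\sum_{n\le x}\lambda(n)^4&\ll x^{1+\eps},\label{fourth}\\
\sum_{x<n\le x+y}\lambda(n)^2&\ll x^\eps(y+x^{3/5}).\label{short}
\end{align}
For $E$ both follow from the divisor bound. For cusp forms, \eqref{fourth} follows from Rankin--Selberg theory for the symmetric square lift \cite{GJ}, and \eqref{short} from the error term of Rankin and Selberg. In particular $\lambda(n)\ll n^{1/4+\eps}$.

\begin{lemma}\label{lem-shift}
Let $N,P\ge1$ and $h\in\Zz$. Let $U$ be smooth and supported in $[1/4,4]^2$, with $\partial_x^j\partial_y^kU\ll_{j,k}P^{j+k}$. Then
\[
\sum_n\lambda(n+h)\lambda(n)U\Bigl(\frac{n+h}N,\frac nN\Bigr)=\int U\Bigl(\frac{x+h}N,\frac xN\Bigr)Q_h\bigl(\log(x+h),\log x\bigr)dx+O(P^2N^{9/10+\eps}),
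\]
where $Q_h$ is a polynomial of degree at most $3$ with coefficients $O((1+|h|)^\eps)$.
\end{lemma}

For $h\ne0$ this is a weak form of the main theorems of \cite{DFI} (for $E$) and \cite{Ha} (for cusp forms, with $Q_h=0$). For $h=0$ it follows by partial summation from the classical asymptotic formulas for $\sum_{n\le x}\lambda(n)^2$.

\subsection{The approximate functional equation}
Let $\chi$ be primitive and $\eps_\chi=q^{-1/2}\sum_x\chi(x)e_q(x)$. The function $\Lambda(f\otimes\chi,s)=q^sL_\infty(f,s)L(f\otimes\chi,s)$ is entire, and
\[
\Lambda(f\otimes\chi,s)=\pm\eps_\chi^2\Lambda(f\otimes\overline\chi,1-s),\qquad
L_\infty(f,s)=\pi^{-s}\Gamma\Bigl(\frac{s+\kappa_1}2\Bigr)\Gamma\Bigl(\frac{s+\kappa_2}2\Bigr).
\]
The sign and the $\kappa_j$ depend only on $f$ and $\chi(-1)$, and $\operatorname{Re}\kappa_j\ge0$. Put $G_t(s)=L_\infty(f,s+it)L_\infty(g,s-it)$ and
\[
Y_t^{\pm}(x)=\frac1{2\pi i}\int_{(2)}\frac{G_{\pm t}(1/2+u)}{G_t(1/2)}e^{u^2}x^{-u}\frac{du}u .
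\]
The usual contour shift \cite[Theorem 5.3]{IK} gives
\begin{multline}\label{afe}
L(f\otimes\chi,\tfrac12+it)L(g\otimes\chi,\tfrac12-it)=\sum_{m,n}\frac{\lambda_f(m)\lambda_g(n)\chi(mn)}{\sqrt{mn}}\Bigl(\frac nm\Bigr)^{it}Y_t^+\Bigl(\frac{mn}{q^2T^{1/2}}\Bigr)\\
\pm\eps_\chi^4\sum_{m,n}\frac{\lambda_f(m)\lambda_g(n)\overline\chi(mn)}{\sqrt{mn}}\Bigl(\frac mn\Bigr)^{it}Y_t^-\Bigl(\frac{mnT^{1/2}}{q^2}\Bigr).
\end{multline}
In Stirling's formula for $G_{\pm t}$, the oscillating factors of $L_\infty(f,\cdot)$ and $L_\infty(g,\cdot)$ cancel. Hence for $t\asymp T$ and all $j,k,B\ge0$,
\begin{equation}\label{Ybound}
(x\partial_x)^j(t\partial_t)^kY_t^\pm(x)\ll_{j,k,B}(1+x/T^2)^{-B},\qquad Y_t^+(x)=1+O\bigl((x/T^2)^{1/4}\bigr).
\end{equation}

\subsection{Exponential sums on tori}
Let $P$ be a Laurent polynomial in $n$ variables over $\Fq$, and let $\Delta\subset\Rr^n$ be the convex hull of $0$ and the exponents occurring in $P$. A face of $\Delta$ not containing $0$ has the form $\Sigma=\Delta\cap\{\xi=1\}$, for a linear form $\xi$ with $\xi\le1$ on $\Delta$. Let $P_\Sigma\neq 0$ be the sum of the terms of $P$ whose exponents lie in $\Sigma$. One calls $P$ \emph{non-degenerate} if no $P_\Sigma$ has a critical point in $(\overline{\mathbf F}_q^\times)^n$. The next bound is due to Adolphson--Sperber \cite{AS} and Denef--Loeser \cite{DL}, and rests on Deligne's work \cite{De}.

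\begin{lemma}\label{lem-AS}
If $P$ is non-degenerate and $\dim\Delta=n$, then
\[
\Bigl|\sum_{x\in(\Fq^\times)^n}e_q(P(x))\Bigr|\le n!\operatorname{vol}(\Delta)\,q^{n/2}.
\]
\end{lemma}

If every exponent has $\ell^1$-norm at most $c$, then $n!\operatorname{vol}(\Delta)\le(2c)^n$.

\section{Traces of words}\label{sec-words}

\subsection{Statements of results}
Besides Theorem \ref{thm-trace} we need two results. On $\ell^2(\Fq^\times)$, let $D_h$ be multiplication by $e_q(hx)$, and let $\cK$ be the real symmetric matrix $(q^{-1/2}\Kl_4(axy))_{x,y}$. It sends a primitive character $\chi$ to $\eps_\chi^4\overline\chi(a)\overline\chi$ and multiplies constants by $q^{-2}$. Let $\widetilde\cK$ agree with $\cK$ on primitive characters and fix the constants. Then $\widetilde\cK$ is unitary and self-adjoint, and $\widetilde\cK-\cK$ has rank one and norm at most one.

\begin{proposition}\label{prop-trace4}
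For $n\ge2$ and $h_1,\dots,h_n\in\Fq^\times$ we have $|\tr(\widetilde\cK D_{h_1}\cdots\widetilde\cK D_{h_n})|\le11^{4n}$.
\end{proposition}

\begin{lemma}\label{lem-sing}
Let $C\ge4$ and $H\ge2$, and let $U_1,\dots,U_H$ be unitary operators on a space of dimension $d$. Suppose that
\[
|\tr(U_{j_1}^*U_{j_2}\cdots U_{j_{2l-1}}^*U_{j_{2l}})|\le C^l
\]
whenever $l\ge1$ and $j_\nu\ne j_{\nu+1}$ for all $\nu\in\Zz/2l\Zz$. Let $k\geq1$ be an integer with $H^k\ge d$. Then
\[
\frac1H\sum_{j=1}^HU_j=A_0+A_1,\qquad\|A_0\|\le\sqrt{2C}\,H^{-1/(2k)},\quad\|A_1\|\le1,\quad\operatorname{rank}A_1\le H .
\]
\end{lemma}

We use the following observation twice. In a product of operators of norm at most one, changing a factor by an operator of rank one and norm at most one changes the trace by at most one.

\subsection{Fourier transforms and M\"obius transformations}
We prove Theorem \ref{thm-trace}. Replace each $\cF$ by the operator which agrees with it on $\ell^2(\Fq)$ and annihilates $\mathbf e_\infty$. This changes the trace by at most $n$, and the new trace is
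\[
q^{-n/2}\sum_{\substack{x_1,\dots,x_n\in\Fq\\ \mu_i(x_i)\ne\infty}}e_q\Bigl(\sum_{i}\mu_i(x_i)x_{i+1}\Bigr),
\]
with indices taken modulo $n$. Since $\mu_i$ moves $\infty$, we can write $\mu_i(x)=a_i+c_i/(x-d_i)$ with $c_i\ne0$. After the substitution $x_i\mapsto x_i+d_i$, the sum runs over $(\Fq^\times)^n$ and the phase is a constant plus
\[
P(x)=\sum_i\Bigl(c_i\frac{x_{i+1}}{x_i}+a_{i-1}x_i+\frac{c_id_{i+1}}{x_i}\Bigr).
\]
By hypothesis some $a_i$ or $d_i$ is non-zero, so $\dim\Delta=n$. If $P$ is non-degenerate, Lemma \ref{lem-AS} bounds the original trace by $4^n+n\le5^n$.

Suppose then that $x$ is a critical point of $P_\Sigma$, where $\Sigma$ is cut out by $\xi=(\xi_1,\dots,\xi_n)$. Let $J_i,A_i,B_i$ be the values at $x$ of the three terms with index $i$, in the order displayed, where a term not belonging to $P_\Sigma$ is given the value $0$. These numbers are not all zero. We have
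\[
J_i\ne0\Rightarrow\xi_{i+1}=\xi_i+1,\qquad A_i\ne0\Rightarrow\xi_i=1,\qquad B_i\ne0\Rightarrow\xi_i=-1,
\]
and the equation $x_i\partial_iP_\Sigma=0$ reads
\begin{equation}\label{flow}
J_{i-1}-J_i+A_i-B_i=0 .
\end{equation}
If all $J_i$ vanished, then $A_i=B_i$, which forces $A_i=B_i=0$ for all $i$. So some $J_i$ is non-zero. They cannot all be non-zero, because $\xi_i$ cannot increase all the way round the cycle.

Take a maximal run $J_i,\dots,J_{j-1}$ of non-zero values. By \eqref{flow} at $i$ and at $j$, both $\xi_i$ and $\xi_j$ lie in $\{\pm1\}$. As $\xi_j=\xi_i+j-i$, we get $j=i+2$, $\xi_i=-1$ and $\xi_{i+2}=1$. The same two equations now say that $J_i+B_i=0$ and $J_{i+1}+A_{i+2}=0$, that is,
\[
x_{i+1}+d_{i+1}=0,\qquad a_{i+1}+c_{i+1}/x_{i+1}=0 .
\]
Thus $\mu_{i+1}(0)=0$, contrary to the hypothesis.\qed

\subsection{Hyper-Kloosterman sums}
We prove Proposition \ref{prop-trace4}. Replacing each $\widetilde\cK$ by $\cK$ changes the trace by at most $n$. Opening the Kloosterman sums, the new trace is $q^{-2n}\sum e_q(P)$, where the sum is over $(\Fq^\times)^{4n}$ and
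\[
P=\sum_{i\mods n}\Bigl(h_ix_i+u_i+v_i+w_i+\frac{ax_ix_{i+1}}{u_iv_iw_i}\Bigr).
\]
Each variable occurs as a monomial, so $\dim\Delta=4n$.

Suppose that $P_\Sigma$ has a critical point. Differentiating in $u_i,v_i,w_i$ shows that $P_\Sigma$ contains either all or none of the last four terms with index $i$. The exponents of these four terms add up to the exponent of $x_ix_{i+1}$, on which $\xi$ is at most $2$. Hence $\xi$ cannot equal $1$ on all four. Therefore $P_\Sigma$ is a non-empty sum of terms $h_ix_i$, and this has no critical point. So $P$ is non-degenerate, and Lemma \ref{lem-AS} bounds the trace by $10^{4n}+n$.\qed

\subsection{Singular values}
We prove Lemma \ref{lem-sing}. Put $A=H^{-1}\sum U_j$ and expand $\tr(A^*A)^k$ into $H^{2k}$ words. In each word, cancel cyclically adjacent letters with the same index for as long as possible. If some letters remain, the trace is at most $C^k$ by hypothesis. A word which cancels completely is determined by a non-crossing pairing of its $2k$ letters and an index for each pair, so there are at most $4^kH^k$ such words. Consequently
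\[
\tr(A^*A)^k\le d\,4^kH^{-k}+C^k\le2C^k .
\]
Let $A_1$ be the part of the singular value decomposition of $A$ belonging to the $H$ largest singular values, and let $A_0=A-A_1$. Then $H\|A_0\|^{2k}\le2C^k$.\qed

\section{Hecke eigenvalues on the modular hyperbola}\label{sec-hyp}

\subsection{Statement of the result}
For weights $V_1,V_2$ and $s\in\Rr$ define
\[
\cE(s)=\frac1N\sum_{m,n}\lambda_f(m)\lambda_g(n)\Bigl(\mathbf 1_{mn\equiv a\mods q}-\frac1q\Bigr)V_1\Bigl(\frac mN\Bigr)\overline{V_2\Bigl(\frac nN\Bigr)}\,e\Bigl(\frac{(m-n)s}N\Bigr).
\]

\begin{proposition}\label{prop-main}
Let $qT^{3/4}\le N\le qT^{4/3}$. For every interval $I\subset[-T^{3/2},T^{3/2}]$ and every $\theta\in\Rr$,
\[
\int_I\cE(s)e(\theta s)\,ds\ll(|I|+T)q^{-2\delta}.
\]
\end{proposition}

In this section we put
\[
R=N/q,\qquad Z=R^{1/300},\qquad H=\lfloor Z\rfloor .
\]
Thus $R\le q^{1/75}$, $Z\ge q^{\eta/400}$, $R^{2/3}\le T$ and $T^{3/2}\le R^2$. By subdividing $I$, or writing it as a difference of two intervals, it suffices to prove
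\begin{equation}\label{goal}
\int_I\cE(s)e(\theta s)\,ds\ll Lq^{-2\delta}\quad\text{when}\quad L:=|I|\in[R^{2/3},2R^{2/3}],\quad I\subset[-2R^2,2R^2].
\end{equation}

\subsection{Hecke points}
Let $G=\SL_2(\Rr)$, $\Gamma=\SL_2(\Zz)$, and
\[
\rn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad\ra(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]
The height of $p\in G$ is $\hgt(p)=\max|vp|^{-2}$, where $v$ runs over the non-zero row vectors in $\Zz^2$. It is left $\Gamma$-invariant and at least $1/2$, and $\hgt(p\omega)\le\|\omega\|^2\hgt(p)$ for $\omega\in G$. Every orbit $\Gamma p$ contains an element of norm $O(\hgt(p)^{1/2})$.

Let $F$ be the usual lift of $f$ to $\Gamma\backslash G$. Suitably normalized, it has the expansion
\[
F(\rn(x)\ra(y))=F_0(y)+\sum_{m\ne0}\lambda_f(|m|)\,y^{1/2}\mathcal W(my)e(mx),
\]
where $\mathcal W(y)$, for $y>0$, is a power of $y$ times $e^{-2\pi y}$ or a $K$-Bessel function. Both $F$ and its first order right Lie derivatives are $O(\hgt^{1/2+\eps})$. Fix $y_0$ such that $\mathcal W(y_0y)\ne0$ for $y\in[1/4,4]$, and define $c$ and $\phi$ by
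\[
\frac{V_1(y)}{y_0^{1/2}\mathcal W(y_0y)}=\int_\Rr c(u)e(uy)\,du\quad(y\in\Rr),\qquad\phi(p)=\int_\Rr c(u)F(p\,\rn(u)\ra(y_0))\,du .
\]
Then $\phi$ is left $\Gamma$-invariant and
\begin{equation}\label{phi}
\phi(\rn(x)\ra(y))=\sum_{m\ge1}\lambda_f(m)\,y^{1/2}V_1(my)e(mx).
\end{equation}
Since $\int|c(u)|(1+|u|)^4du\ll q^\eps$, the function $\phi$ and its first order right Lie derivatives are $O(q^\eps\hgt^{1/2+\eps})$.

Put $\tau_b=\ra(1/q)\rn(-b)$ for $0\le b<q$, and $\tau_\infty=\ra(q)$. Define
\[
r_f(p)=q^{-1/2}\sum_{b\in\Pp}\phi(\tau_bp)\,\mathbf e_b ,
\]
and define $r_g(p)$ in the same way from $g$ and $V_2$.

\begin{lemma}\label{lem-r}
Let $r$ be $r_f$ or $r_g$, and let $\hgt(p)\le q$.
\begin{enumerate}
\item For $\gamma\in\Gamma$ we have $r(\gamma p)=\rho(\gamma)r(p)$.
\item There is $b_0$, depending only on $p$, such that $r(p)=z\mathbf e_{b_0}+u$ with $|z|\ll q^\eps\hgt(p)^{1/2}$ and $\|u\|\ll q^\eps$.
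\item If $\omega\in G$ and $\|\omega-1\|\le1/2$, then $\|r(p\omega)-r(p)\|\ll q^\eps\|\omega-1\|\hgt(p)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An integer matrix of determinant $q$ is determined, up to left multiplication by $\Gamma$, by its kernel modulo $q$. The kernel of $\sqrt q\,\tau_b$ is the line $b$. Hence $\Gamma\tau_b\gamma=\Gamma\tau_{\gamma^{-1}b}$, which is (1).

We have $\hgt(\tau_bp)\le q\hgt(p)$ for all $b$. By the bounds for $\phi$ and its derivatives, (2) and (3) follow once we find $b_0$ with
\begin{equation}\label{heights}
\sum_{b\ne b_0}\hgt(\tau_bp)\ll q\log q .
\end{equation}
The lattices $\Lambda_b=\Zz^2\sqrt q\,\tau_b$ are the sublattices of index $q$ in $\Zz^2$, and any two meet in $q\Zz^2$. Let $v$ attain the maximum in the definition of $\hgt(p)$, and choose $b_0$ with $v\in\Lambda_{b_0}$. For $b\ne b_0$ choose $v_b\in\Lambda_b$ with $\hgt(\tau_bp)=q|v_bp|^{-2}$; then $|v_bp|^2\le2q$.

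If $v_b\in q\Zz^2$, then $\hgt(\tau_bp)\le\hgt(p)/q\le1$. The other $v_b$ are distinct and not proportional to $v$. In a unimodular plane lattice, the vectors not proportional to a given shortest vector have length at least $1$, and $O(X^2)$ of them have length at most $X$. This gives \eqref{heights}.
\end{proof}

\subsection{The horocycle}
Let $p_s=\ra(1/R)\rn(s)$. For finite $b$ we have $\tau_bp_s=\rn(s/N-b/q)\ra(1/N)$. So \eqref{phi} shows that the coordinate of $\cF r_f(p_s)$ at $x\in\Fq$ is
\begin{equation}\label{coords}
N^{-1/2}\sum_{m\equiv x\mods q}\lambda_f(m)V_1\Bigl(\frac mN\Bigr)e\Bigl(\frac{ms}N\Bigr).
\end{equation}
Its coordinate at $\infty$ is zero by \eqref{phi}, because $q/R>4$. Let $K=\cF^{-1}\rho(x\mapsto a/x)\cF$, and let $\Pi$ be the orthogonal projection onto $\mathbf e_0$. It follows that
\begin{equation}\label{Eformula}
\cE(s)=\bigl\langle(K-\Pi)r_f(p_s),r_g(p_s)\bigr\rangle .
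\end{equation}
The operator $K$ is unitary and self-adjoint, and
\begin{equation}\label{Kword}
K=\cF\rho(x\mapsto-a/x)\cF .
\end{equation}

For $v=(c,d)$ we have $|vp_s|^2=(c^2+(cs+dR)^2)/R$, so $\hgt(p_s)\le R$. The diagonal entry of $K$ at $b\in\Fq$ is $q^{-1}\sum_{x\ne0}e_q(bx-ab/x)$, and the entry at $\infty$ is zero. By Weil's bound, all diagonal entries of $K-\Pi$ are $O(q^{-1/2})$. Lemma \ref{lem-r}(2) now yields
\begin{equation}\label{Epointwise}
\cE(s)\ll q^\eps\hgt(p_s)^{1/2}.
\end{equation}

We claim that for $X\ge1$,
\begin{equation}\label{measure}
\operatorname{meas}\{s\in I:\hgt(p_s)>X\}\ll L/X+(R/X)^{1/2}.
\end{equation}
Indeed, such an $s$ satisfies $|s+dR/c|\le(R/X)^{1/2}/c$ for a reduced fraction $d/c$ with $1\le c\le(R/X)^{1/2}$. Fractions with $C\le c<2C$ are spaced at least $(2C)^{-2}$ apart, so $O(1+C^2L/R)$ of them can occur. Summation over dyadic $C$ proves the claim.

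From \eqref{Epointwise} and \eqref{measure}, by dyadic summation over the height, we obtain
\begin{equation}\label{discard}
\int_{S}|\cE(s)|\,ds+\int_{\substack{s\in I\\ \hgt(p_s)>Z/2}}|\cE(s)|\,ds\ll q^\eps LZ^{-1/2}
\end{equation}
for every set $S\subset I$ of measure $O(L/Z)$. We also obtain
\begin{equation}\label{meanheight}
\int_{\substack{s\in I\\ \hgt(p_s)\le2Z}}\hgt(p_s)\,ds\ll L\log q .
\end{equation}

\subsection{Almost orthogonality}
Choose $\ell\in[Z^5,2Z^5]$ such that $L/\ell$ is an integer.

\begin{lemma}\label{lem-bessel}
Let $S$ be a measurable subset of an interval of length $\ell$, with $\hgt(p_s)\le Z$ for $s\in S$. Then for every vector $u$,
\[
\int_S|\langle r_f(p_s),u\rangle|^2ds\ll q^\eps Z^2\|u\|^2 .
\]
\end{lemma}

\begin{proof}
Put $\mathcal G(s,s')=\langle r_f(p_s),r_f(p_{s'})\rangle$. By duality and Schur's test it is enough to show that $\int_S|\mathcal G(s,s')|\,ds'\ll q^\eps Z^2$ for $s\in S$. Lemma \ref{lem-r}(2) gives $\mathcal G(s,s')\ll q^\eps Z$, which suffices for $|s-s'|\le Z$.

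For $Z<|s-s'|\le\ell$ we use \eqref{coords} to write
\[
\mathcal G(s,s')=\frac1N\sum_{|j|\le4R}e\Bigl(\frac{js}R\Bigr)\sum_n\lambda_f(n+qj)\lambda_f(n)V_1\Bigl(\frac{n+qj}N\Bigr)\overline{V_1\Bigl(\frac nN\Bigr)}\,e\Bigl(\frac{n(s-s')}N\Bigr).
\]
Apply Lemma \ref{lem-shift} with $P=\ell$. The main terms are negligible, since each integration by parts gains a factor $q^\eps/Z$. Hence $\mathcal G(s,s')\ll R\ell^2q^{-1/10+\eps}\ll1/\ell$.
\end{proof}

\subsection{Recurrence}
Cut $I$ into intervals $I_j=[s_j,s_j+\ell)$. Call $j$ \emph{good} if $|s_j|\ge L/Z$ and $\hgt(p_s)\le Z$ for some $s\in I_j$. For good $j$ we have $\hgt(p_{s_j})\ll Z\ell^2$, so
\[
p_{s_j}=\gamma_j\tilde p_j,\qquad\gamma_j\in\Gamma,\qquad\|\tilde p_j\|\ll Z^{11/2}.
\]
Cover the relevant ball in the space of $2\times2$ matrices by cubes of side $Z^{-35/2}$. This divides the good indices into $O(Z^{92})$ classes, and $\|\tilde p_k^{-1}\tilde p_j-1\|\ll Z^{-12}$ when $j$ and $k$ are in the same class. For such $j,k$ and for $0\le s\le\ell$,
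\begin{equation}\label{close}
p_{s_j+s}=\gamma_j\gamma_k^{-1}\,p_{s_k+s}\,\omega,\qquad\omega=\rn(-s)\tilde p_k^{-1}\tilde p_j\rn(s),\qquad\|\omega-1\|\ll Z^{-2}.
\end{equation}

\begin{lemma}\label{lem-packets}
After discarding good indices whose intervals have total length $O(L/Z)$, the others can be divided into packets of $H$ indices with the following properties. Each packet lies in one class. For distinct $j,k$ in a packet, the transformation $\gamma_j\gamma_k^{-1}$ of $\Pp$ fixes neither $0$ nor $\infty$, and does not interchange them.
\end{lemma}

\begin{proof}
Say that $j$ and $k$ in the same class \emph{conflict} if $\gamma=\gamma_j\gamma_k^{-1}$ fixes $0$, fixes $\infty$, or interchanges the two, modulo $q$. This relation is symmetric. By \eqref{close} with $s=0$, the entries of $\gamma$ are $O(R^3)$, hence smaller than $q$ in absolute value. So in case of conflict, $\pm\gamma$ is one of
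\[
\begin{pmatrix}1&n\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\n&1\end{pmatrix},\qquad\begin{pmatrix}0&-1\\1&0\end{pmatrix}\qquad(n\in\Zz).
\]

Fix $k$. The points $z_j=(s_j+i)/R$ are $1$-separated in the hyperbolic plane, and by \eqref{close} the point $z_j$ is at bounded distance from $\gamma z_k$. Hence each $\gamma$ arises from $O(1)$ indices $j$. In the first case, $|n|\ll|z_j-z_k|+1/R\ll1$. In the second case, $-1/z_j$ is at bounded distance from $-1/z_k-n$, so
\[
|n|\ll|z_j|^{-1}+|z_k|^{-1}\ll RZ/L\le ZR^{1/3}.
\]
Thus every index conflicts with at most $D\ll ZR^{1/3}$ indices, itself included.

From any $HD$ indices in one class we can select greedily $H$ of which no two conflict. We remove such packets for as long as possible. In total $O(Z^{92}HD)$ indices remain, and their intervals have total length $O(Z^{99}R^{1/3})=O(L/Z)$.
\end{proof}

\subsection{Conclusion of the proof}
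By \eqref{discard}, the intervals not belonging to a packet contribute $O(q^\eps LZ^{-1/2})$ to \eqref{goal}.

Let $J$ be a packet. Fix $j_0\in J$, and put
\[
S_J=\{s\in[0,\ell):\hgt(p_{s_{j_0}+s})\le Z\},\qquad x_s=r_f(p_{s_{j_0}+s}),\qquad y_s=r_g(p_{s_{j_0}+s}).
\]
By \eqref{close}, for given $s$ the heights of the points $p_{s_j+s}$ with $j\in J$ agree up to a factor $2$. So \eqref{discard} also covers the points $s_j+s$ with $s\notin S_J$, for all packets together.

Define
\[
U_j=e(\theta s_j)\,\rho(\gamma_j\gamma_{j_0}^{-1})^{-1}K\rho(\gamma_j\gamma_{j_0}^{-1}),\qquad A=\frac1H\sum_{j\in J}U_j,
\]
and let $B$ be the same average with $\Pi$ in place of $K$. Then $\|B\|\le1$ and $\operatorname{rank}B\le H$. By \eqref{Eformula}, \eqref{close} and Lemma \ref{lem-r}, for $s\in S_J$ we have
\begin{equation}\label{packet}
\frac1H\sum_{j\in J}e(\theta s_j)\cE(s_j+s)=\langle(A-B)x_s,y_s\rangle+O(q^\eps Z^{-1}).
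\end{equation}

Let $j_1,\dots,j_{2l}\in J$ with $j_\nu\ne j_{\nu+1}$ cyclically. Then
\[
|\tr(U_{j_1}^*U_{j_2}\cdots U_{j_{2l}})|=\Bigl|\tr\prod_{\nu=1}^{2l}K\rho(\gamma_{j_\nu}\gamma_{j_{\nu+1}}^{-1})\Bigr| .
\]
By \eqref{Kword} and Lemma \ref{lem-packets}, Theorem \ref{thm-trace} applies with $n=4l$ and bounds this by $5^{4l}$. We have $H\ge q^{\eta/401}$, so Lemma \ref{lem-sing} applies with $k=\lceil402/\eta\rceil\le403/\eta$. It gives
\[
A-B=A_0+A_1,\qquad\|A_0\|\ll q^{-\eta^2/(401\cdot806)}\le q^{-3\delta},\qquad\|A_1\|\le2,\qquad\operatorname{rank}A_1\le2H .
\]

Applying Lemma \ref{lem-bessel} to the singular vectors of $A_1$, we find $\int_{S_J}\|A_1x_s\|^2ds\ll q^\eps Z^3$. Also $\|y_s\|^2\ll q^\eps Z$ on $S_J$. By the Cauchy--Schwarz inequality,
\[
\int_{S_J}|\langle A_1x_s,y_s\rangle|\,ds\ll q^\eps(Z^4\ell)^{1/2}\ll q^\eps\ell Z^{-1/2}.
\]
By Lemma \ref{lem-r}(2) and the comparability of the heights,
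\[
H\int_{S_J}|\langle A_0x_s,y_s\rangle|\,ds\ll q^{-3\delta+\eps}\sum_{j\in J}\int_{S_J}\hgt(p_{s_j+s})\,ds ,
\]
and the heights on the right are at most $2Z$.

Now multiply \eqref{packet} by $He(\theta s)$, integrate over $S_J$, and sum over the at most $L/(H\ell)$ packets. Using \eqref{meanheight} we arrive at
\[
\int_I\cE(s)e(\theta s)\,ds\ll q^\eps L\,(Z^{-1/2}+q^{-3\delta}).
\]
This proves \eqref{goal}, and with it Proposition \ref{prop-main}.\qed

\section{Bilinear forms in hyper-Kloosterman sums}\label{sec-dual}

\subsection{Statement of the result}
For weights $V_1,V_2$ define
\[
\cE^*(s)=\frac1{N\sqrt q}\sum_{(mn,q)=1}\lambda_f(m)\lambda_g(n)\Kl_4(amn)V_1\Bigl(\frac mN\Bigr)\overline{V_2\Bigl(\frac nN\Bigr)}\,e\Bigl(\frac{(m-n)s}N\Bigr).
\]

\begin{proposition}\label{prop-dual}
Let $1\le N\le qT^{4/5}$. For every interval $I$,
\[
\int_I\cE^*(s)\,ds\ll(|I|+T)q^{-2\delta}.
\]
\end{proposition}

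If $N\le q^{1/3}$, then $\cE^*(s)\ll q^{-1/6+\eps}$ by Deligne's bound and \eqref{fourth}. So we may assume that $N>q^{1/3}$ and $|I|\le T$. Again we put $R=N/q$, so that now $R\le T^{4/5}$.

\subsection{Mean values}
Let $\alpha_s\in\ell^2(\Fq^\times)$ have the coordinates \eqref{coords}, and define $\beta_s$ likewise from $g$ and $V_2$. Then
\begin{equation}\label{dualshift}
\cE^*(s)=\langle\cK\alpha_s,\beta_s\rangle,\qquad\alpha_{s+hR}=D_h\alpha_s,\qquad\beta_{s+hR}=D_h\beta_s\qquad(h\in\Zz).
\end{equation}
Majorizing an interval $I'$ of length at most $X$ by a Fej\'er kernel gives
\begin{equation}\label{fejer}
\int_{I'}\Bigl|\sum_mz_me\Bigl(\frac{ms}N\Bigr)\Bigr|^2ds\ll X\sum_{|m-n|<N/X}|z_mz_n| .
\end{equation}
Apply this with $X=R$ to each coordinate of $\alpha_s$ and $\beta_s$. Only the terms $m=n$ occur, and so for every interval $I'$
\begin{equation}\label{dualnorm}
\int_{I'}(\|\alpha_s\|^2+\|\beta_s\|^2)\,ds\ll q^\eps(|I'|+R).
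\end{equation}
Next let $u\in\ell^2(\Fq^\times)$, viewed as a $q$-periodic function on $\Zz$ vanishing on $q\Zz$. We use \eqref{fejer} with $X=T$, and then \eqref{short}, noting that $N^{3/5}\le N/T$. This gives
\begin{equation}\label{dualbessel}
\int_I|\langle\alpha_s,u\rangle|^2ds\ll\frac TN\sum_{N/4\le n\le4N}|u(n)|^2\sum_{|m-n|<N/T}\lambda_f(m)^2\ll q^\eps T^{4/5}\|u\|^2 .
\end{equation}

\subsection{Proof of Proposition \ref{prop-dual}}
Let $H=\lfloor T^{1/10}\rfloor$. By \eqref{dualnorm}, translating $I$ by $hR$ with $1\le h\le H$ changes the integral by $O(q^\eps HR)$. Averaging over $h$ and using \eqref{dualshift}, we get
\[
\int_I\cE^*(s)\,ds=\int_I\langle A\alpha_s,\beta_s\rangle\,ds+O(q^\eps T^{9/10}),\qquad A=\frac1H\sum_{h=1}^HD_h^{-1}\cK D_h .
\]
By Proposition \ref{prop-trace4}, the operators $D_h^{-1}\widetilde\cK D_h$ satisfy the hypothesis of Lemma \ref{lem-sing} with $C=11^8$. Since $H\ge q^{\eta/11}$, we may take $k=\lceil11/\eta\rceil\le12/\eta$. As $\widetilde\cK-\cK$ has rank one, it follows that
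\[
A=A_0+A_1,\qquad\|A_0\|\ll q^{-\eta^2/264},\qquad\|A_1\|\le2,\qquad\operatorname{rank}A_1\le2H .
\]
By \eqref{dualnorm}, the operator $A_0$ contributes $O(Tq^{-\eta^2/264+\eps})$. By \eqref{dualbessel}, \eqref{dualnorm} and the Cauchy--Schwarz inequality, $A_1$ contributes $\ll q^\eps(HT^{4/5}\cdot T)^{1/2}\le q^\eps T^{19/20}$.\qed

\section{Evaluation of the moment}\label{sec-eval}

\subsection{Thin strips}
Take $V_1=W_1$ and $V_2=\overline{W_2}$. By Fourier inversion, the difference of the two sums in Theorem \ref{thm-strip} equals
\[
\frac NT\int_\Rr\widehat W_3\Bigl(\frac sT\Bigr)e\Bigl(-\frac{hs}N\Bigr)\cE(s)\,ds .
\]
The range $|s|>T^{3/2}$ is negligible. Integration by parts and Proposition \ref{prop-main} bound the rest by $O(Nq^{-2\delta})$. This proves Theorem \ref{thm-strip}.\qed

\subsection{First steps}
We turn to Theorem \ref{thm-moment}. For $\sigma=\pm1$ and $(x,q)=1$, orthogonality gives
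\begin{align}
\frac2{q-1}\sideset{}{^*}\sum_{\chi(-1)=\sigma}\overline\chi(a)\chi(x)&=\Bigl(\mathbf 1_{x\equiv a}-\frac1{q-1}\Bigr)+\sigma\Bigl(\mathbf 1_{x\equiv-a}-\frac1{q-1}\Bigr),\label{orth1}\\
\frac2{q-1}\sideset{}{^*}\sum_{\chi(-1)=\sigma}\eps_\chi^4\,\overline\chi(ax)&=\frac{\Kl_4(ax)+\sigma\Kl_4(-ax)}{\sqrt q}+O(q^{-3}).\label{orth2}
\end{align}
We insert \eqref{afe} into $M_{f,g}(q,T;a)$ and treat each parity separately. After the integration over $t$, the two sums in \eqref{afe} carry the factors
\[
w^\pm(m,n)=\frac1{\sqrt{mn}}\int_\Rr W\Bigl(\frac tT\Bigr)\Bigl(\frac nm\Bigr)^{\pm it}Y_t^\pm\Bigl(\frac{mn}{q^2T^{\pm1/2}}\Bigr)\frac{dt}T .
\]
By \eqref{Ybound} and integration by parts, we may restrict, with negligible error, to
\[
|m-n|\le q^\eps m/T,\qquad m\le q^{1+\eps}T^{1\pm1/4}.
\]
We make the first truncation smoothly, and we apply a smooth dyadic partition of unity to $m$. Then $w^\pm$ becomes a sum of $O(\log q)$ functions
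\[
\frac1N\,\Omega\Bigl(\frac mN,\frac{m-n}{N/T}\Bigr),\qquad1\le N\le q^{1+\eps}T^{1\pm1/4}.
\]
Here $\Omega(x,z)$ is supported in $[1/2,2]\times[-q^\eps,q^\eps]$. Since $n/m=1-z/(Tx)$, it follows from \eqref{Ybound} that $\partial_x^j\partial_z^k\Omega\ll_{j,k}q^{j\eps}$.

Let $V$ be a fixed real weight equal to $1$ on $[1/3,3]$. By Fourier inversion,
\begin{equation}\label{separate}
\Omega\Bigl(\frac mN,\frac{m-n}{N/T}\Bigr)=\frac1T\iint\widehat\Omega\Bigl(\xi,\frac sT\Bigr)V\Bigl(\frac mN\Bigr)e\Bigl(\frac{\xi m}N\Bigr)V\Bigl(\frac nN\Bigr)e\Bigl(\frac{(m-n)s}N\Bigr)ds\,d\xi .
\end{equation}
The integrals may be truncated at $|\xi|\le q^{2\eps}$ and $|s|\le q^{2\eps}T$. In this range $V(x)e(\xi x)$ is a weight, and $\widehat\Omega$ and its first derivatives are $O(q^{2\eps})$.

\subsection{The dual sum}
Here $N\le q^{1+\eps}T^{3/4}\le qT^{4/5}$. The error term in \eqref{orth2} contributes $O(q^{-1})$. To the remaining terms we apply \eqref{separate}, integrate by parts in $s$, and use Proposition \ref{prop-dual} for the residues $a$ and $q-a$. The dual sum therefore contributes $O(q^{-2\delta+\eps})$.

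\subsection{The long part of the first sum}
Let $qT^{3/4}\le N\le q^{1+\eps}T^{5/4}$. We replace $1/(q-1)$ by $1/q$ in \eqref{orth1} and drop the condition $(mn,q)=1$. As $\lambda(n)\ll n^{1/4+\eps}$, the cost is $O(N^{3/2+\eps}q^{-2})=O(q^{-1/3})$. Now \eqref{separate}, integration by parts and Proposition \ref{prop-main} show that these terms contribute $O(q^{-2\delta+\eps})$.

\subsection{The short part and the main term}
Let $N<qT^{3/4}$. By \eqref{fourth}, the terms $1/(q-1)$ in \eqref{orth1} contribute
\[
\ll q^{-1+\eps}(1+N/T)\ll q^\eps T^{-1/4}.
\]

Next consider the pairs with $m\ne n$ and $mn\equiv\pm a\mods q$, for a fixed sign. There are $O(q^\eps N/T)$ possible values of $h=m-n\neq0$. For each of them, the congruence $n(n+h)\equiv\pm a$ confines $n$ to at most two classes modulo $q$. So the number of pairs is
\[
\ll q^\eps\frac NT\Bigl(1+\frac Nq\Bigr)\ll q^\eps NT^{-1/4}.
\]
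Since $|m-n|<q/2$, each of $m$ and $n$ determines the other. By H\"older's inequality with exponents $(2,4,4)$ and \eqref{fourth}, these pairs contribute
\[
\ll q^\eps N^{-1}(NT^{-1/4})^{1/2}N^{1/2}=q^\eps T^{-1/8}.
\]

There remain the terms with $m=n$ and $n^2\equiv\pm a\mods q$. Those with $n>\sqrt q$ lie in $O(1)$ residue classes and satisfy $n\ll qT$. Each is $O(n^{-1/2+\eps})$, so together they contribute $O(q^{-1/4+\eps})$. For $n<\sqrt q$ the partition of unity sums to one, and \eqref{Ybound} gives, for either parity,
\[
w^+(n,n)=\frac1n\Bigl(\int_\Rr W(t)\,dt+O(q^{-1/4})\Bigr).
\]
When the two parities are added, the terms with $n^2\equiv-a$ cancel up to $O(q^{-1/4})$, because of the factor $\sigma$ in \eqref{orth1}. The congruence $n^2\equiv a$ with $n<\sqrt q$ means that $n^2=a$, and this gives the stated main term. All the errors are $O(q^{-\delta})$, and Theorem \ref{thm-moment} follows.\qed

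\end{document}
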